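# Pfaffians, Kolyvagin systems and the exact structure of Selmer groups in Hida families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Da Ronche, Longo, Vigni and Zerman determined the Shafarevich–Tate module of a Hida family up to pseudo-isomorphism, assuming that the coefficient ring is a power series ring and that the big Heegner point is not torsion. We determine the whole dual Selmer module up to isomorphism, over an arbitrary branch and in arbitrary rank. We need only that the Kolyvagin system of big Heegner points is non-zero, and we verify this for a large class of families. The result applies to every specialization. The main step is to show that, over any complete local coefficient ring, Kolyvagin systems of Heegner type are multiples of one explicit system made of Pfaffians.

## 1. Introduction

### 1.1. Setting

Let $p\ge5$ be a prime not dividing $N$. Let $K$ be an imaginary quadratic field of discriminant $D_K<-4$ prime to $Np$, in which all primes dividing $N$ split. Write $\tau$ for complex conjugation.

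Let $(R,\mathfrak m)$ be a branch of a Hida family of tame level $N$, as in [Ho2, §2.1]. It is a complete local domain, finite over the Iwasawa algebra $\Lambda$, and need not be normal. Let $T=\mathbf T\otimes\Theta^{-1}$ be the self-dual twist of the big Galois representation, with ordinary filtration $0\to F^+T\to T\to F^-T\to0$. Put $\bar T=T/\mathfrak mT$ and $R_s=R/\mathfrak m^s$. We assume:

* **(H1)** $\bar T$ is absolutely irreducible, and $T$ is free of rank two with determinant $R(1)$.
* **(H2)** $H^0(K_v,F^-\bar T)=0$ for $v\mid p$.
* **(H3)** $H^1_{\rm ur}(K_v,T)\to H^1_{\rm ur}(K_v,\bar T)$ is surjective for $v\mid N$.

The Kolyvagin system used in [DLVZ, §4.2] is constructed under Büyükboduk's hypotheses (H.stz) and (H.Tam). The first is (H2). In the setting of [Bü, §3], the second forces $H^0(K_v,\bar T)=0$ for $v\mid N$, and so implies (H3). The condition $D_K<-4$ is implicit in [DLVZ, §3.1].

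Let $X=X^+\oplus X^-$ be the Pontryagin dual of the Greenberg Selmer group $\mathrm{Sel}(K,T\otimes R^\vee)$, decomposed under $\tau$. Its torsion submodule is the dual of the big Shafarevich–Tate group.

Let $\mathcal P_t$ be the set of primes $\ell\nmid NpD_K$ whose Frobenius is conjugate to $\tau$ on $K(T/\mathfrak m^tT)$. We identify a squarefree integer $n$ with its set of prime factors, of cardinality $|n|$. Howard's big Heegner points give a universal Kolyvagin system $\kappa$, with classes $\kappa_n\in H^1(K,T/\mathfrak m^sT)$ for $n\subset\mathcal P_t$ and $t\ge s$ (see §5).

At $\ell\in\mathcal P_t$, a $\tau$-eigenclass has a finite coordinate $f_\ell$ and a singular coordinate $\partial_\ell$, both in $R_s$ (see §3.2). As in [DLVZ], put
$$\mathfrak C_r=\varprojlim_s\ \bigcap_{t\ge 2s}\big(f_\ell(\kappa_n):\ n\subset\mathcal P_t,\ |n|\le r,\ \ell\in\mathcal P_t\setminus n\big)\ \subset R .$$

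### 1.2. Previous results

Over discrete valuation rings, structure theorems go back to Kolyvagin [Ko]; see also [Ho1], [Zh], [Za] and [Ki]. For the Kolyvagin systems of Mazur and Rubin [MR1], which do not include Heegner systems, there are results over Gorenstein rings [BSS] and over $\Lambda$ [An]. Anticyclotomic Shafarevich–Tate modules are treated in [DLV].

For Hida families, the best structure theorem I know is [DLVZ, Theorem A]. It assumes that $R=\Lambda$, that $p\nmid h_K$, that the Galois image contains $\mathbb Z_p^\times$, and that $\kappa_1$ is not torsion (Howard's conjecture). It expresses the Fitting ideals of $X^\pm_{\rm tors}$, **after localization at height-one primes**, as alternating products of the $\mathfrak C_r$. The companion theorem on specializations excludes finitely many primes, and the authors ask what happens there.

### 1.3. New results

Let $Y$ be the cokernel of an alternating $m\times m$ matrix, and let $i\ge0$ with $i\equiv m \pmod 2$. Write $\mathrm{Pf}_i(Y)$ for the ideal generated by the principal Pfaffians of size $m-i$; it is the unit ideal if $i\ge m$. It depends only on $Y$ (Lemma 2.1).

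**Theorem A.** *Assume (H1)–(H3) and $\kappa\ne0$.*

1. *Both $X^+$ and $X^-$ are cokernels of alternating matrices over $R$. The size is odd for exactly one sign $\epsilon$. Put $\epsilon_r=(-1)^r\epsilon$ and $\mathfrak P_r=\mathrm{Pf}_r(X^{-\epsilon_r})$.*

2. *The module of universal Kolyvagin systems is free of rank one. Write $\kappa=\theta\pi$ with $\pi$ a generator and $\theta\in R$. For all $r,i\ge0$ there are equalities of ideals*
$$\mathfrak C_r=\theta\,\mathfrak P_r\mathfrak P_{r+1},\qquad \mathrm{Fitt}_i(X^\pm)=\sum_{j+j'=2i,\ \epsilon_j=\mp}\mathfrak P_j\mathfrak P_{j'} .$$
*In particular $\mathfrak C_r=\theta R$ for large $r$, and $\mathfrak C_0^2=\theta^2\,\mathrm{Fitt}_1(X)$.*

3. *For all $t\ge s$,*
$$X^\pm/\mathfrak m^sX^\pm\ \cong\ \Big(\bigoplus_{\ell\in\mathcal P_t}R_s\,[\ell]\Big)\Big/\Big\langle\sum_{\ell\mid n}\partial_\ell(\pi_n)[\ell]\ :\ n\subset\mathcal P_t,\ \epsilon_{|n|}=\pm\Big\rangle .$$
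*Consequently the local coordinates of $\kappa$ determine $X^\pm$ and $X^\pm_{\rm tors}$ up to isomorphism.*

**Corollary B.** *Keep these hypotheses.*

1. *Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$. For every continuous $\eta:R\to\mathcal O$, the dual Selmer group of the specialization at $\eta$ is $X\otimes_\eta\mathcal O$. Thus Theorem A(3) determines the Selmer and Shafarevich–Tate groups of all specializations.*

2. *Let $\eta:R\to V$ be any homomorphism to a discrete valuation ring with uniformizer $\varpi$, such that $\eta(\theta)\neq0$. Then*
$$X^\pm\otimes_\eta V\cong V^{r^\pm}\oplus\bigoplus_{i\ge0}(V/\varpi^{d_i^\pm})^2,\qquad d_0^\pm\ge d_1^\pm\ge\cdots.$$
*The valuation $c_r$ of $\eta(\mathfrak C_r)V$ is finite if and only if $r\ge\max(r^+,r^-)-1$. For such $r$,*
$$c_r-c_{r+1}=d^{\delta}_{(r-r^\delta)/2},\qquad\delta=-\epsilon_r .$$

3. *The class $\kappa_1$ is non-torsion if and only if $X$ has rank one.*

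The case $R=\Lambda$, $V=\Lambda_{\mathfrak p}$, $r^++r^-=1$ of part (2) is [DLVZ, Theorem A].

The hypothesis $\kappa\ne0$ is weaker than Howard's conjecture, and it can be proved with no assumption on ranks.

**Theorem C.** *Assume (H1)–(H3). Suppose that some specialization $\eta$ with $\eta\circ\Theta=1$ is the ordinary $p$-stabilization of a non-CM newform $f\in S_2(\Gamma_0(N))$.*

1. *If $p$ splits in $K$, or if some prime divides $N$ exactly once, then $\kappa\neq0$.*
2. *Suppose that $f$ belongs to an elliptic curve with surjective mod $p$ representation, that $p$ splits in $K$, and that $D_K$ is odd. Then $\theta$ is a unit, so Theorem A holds with $\pi=\kappa$ and $\theta=1$.*

The difference between isomorphism and pseudo-isomorphism matters here. Over $\Lambda=\mathbb Z_p[[u]]$, the alternating $3\times3$ matrix with upper entries $p,u,0$ has cokernel $\mathfrak m\oplus\Lambda/\mathfrak m$. No height-one localization distinguishes this module from $\Lambda$, yet each of its specializations has non-zero torsion.

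I do not prove Howard's conjecture, and (H2) and (H3) remain hypotheses.

**Sources of ideas.** Presenting Selmer groups by skew matrices is an idea of [MR2] and [BKLPR]. Building relation matrices from Kolyvagin classes goes back to Kolyvagin and to Kurihara [Ku]. Step 1 in §4 adapts Kolyvagin's prime-exchange argument, and Step 4 extends generation results of [Ko] and [Zh]. The local computation in §5 is a variant of Nekovář's [Ne]. Theorem C is deduced from the weight-two theorems of [Sw] and [BCGS].

## 2. Pfaffian ideals

Let $A$ be an alternating matrix indexed by a totally ordered set, and let $A_J$ be its principal submatrix on a finite subset $J$. We have $\mathrm{Pf}(A_\emptyset)=1$. Put $\mathrm{sg}(\ell,J)=(-1)^{\#\{q\in J:\,q<\ell\}}$. For $|J|$ odd, expansion along a row gives
$$\sum_{q\in J}\mathrm{sg}(q,J)\,A_{\ell q}\,\mathrm{Pf}(A_{J\setminus q})=\begin{cases}\mathrm{sg}(\ell,J)\,\mathrm{Pf}(A_{J\cup\ell})&\ell\notin J,\\0&\ell\in J.\end{cases}\tag{2.1}$$
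For a finite matrix, define $\mathrm{Pf}_i(A)$ as in §1.3.

**Lemma 2.1.** *Let $A$ be an alternating $m\times m$ matrix over a complete noetherian local ring $R$ with finite residue field of odd characteristic. Let $Y=\operatorname{coker}A$.*

(a) *If $A'$ arises from $A$ by adding or deleting one index, then $\mathrm{Pf}_i(A')\subset\mathrm{Pf}_{i+1}(A)$. Also $\mathrm{Pf}_i(A)\subset\mathrm{Pf}_{i+2}(A)$.*

(b) *The ideal $\mathrm{Pf}_i(A)$ depends only on $Y$.*

(c) *$\mathrm{Fitt}_i(Y)=\sum\mathrm{Pf}_j(Y)\mathrm{Pf}_{j'}(Y)$, summed over $j,j'\ge0$ with $j+j'=2i$ and $j\equiv m\pmod 2$.*

*Proof.* Part (a) follows from (2.1).

(b) The ideals are unchanged by a congruence $A\mapsto P^tAP$ with $P$ invertible, and by removing a direct summand $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. So it suffices to compare matrices $A,A'$ with entries in $\mathfrak m$ and isomorphic cokernels.

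Such matrices have the same size $m$, and the isomorphism lifts to $\mathrm{GL}_m(R)$. After a congruence they therefore have the same image. Two surjections from $R^m$ onto one module differ by an automorphism, so $A'=AU$ with $U$ invertible. Transposing gives $AU=U^tA$.

By faithful flatness we may replace $R$ by a finite unramified extension. Hensel's lemma in the finite algebra $R[U]$ then gives $U=P^2$ with $P$ a polynomial in $U$. Hence $A'=AP^2=P^tAP$.

(c) Take anticommuting variables $\xi_1,\dots,\xi_m,\zeta_1,\dots,\zeta_m$ and put $\omega(\xi)=\frac12\xi^tA\xi$. Then $\exp\omega(\xi)=\sum_J\mathrm{Pf}(A_J)\xi_J$, and
$$\exp(2\xi^tA\zeta)=\exp\big(\omega(\xi+\zeta)\big)\exp\big(-\omega(\xi-\zeta)\big).$$
These identities hold for the generic matrix over $\mathbb Q$ and have integral coefficients, so they hold over $R$.

In degree $2d$, the coefficients on the left are $\pm2^d$ times the $d\times d$ minors. In the variables $\xi+\zeta$ and $\xi-\zeta$, the coefficients on the right are the products $\pm\mathrm{Pf}(A_I)\mathrm{Pf}(A_J)$ with $|I|+|J|=2d$. The change of variables is invertible, so the two families generate the same ideal. For $i\le m$ take $d=m-i$; the terms with $j>m$ or $j'>m$ are redundant by (a). For $i>m$ both sides are $R$. ∎

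## 3. Selmer groups and alternating matrices

Sections 3 and 4 are more general than §1. Here $R$ is **any** complete noetherian local ring with finite residue field $k$ of characteristic $p\ge5$. The module $T$ is a continuous representation of $G_{\mathbb Q}$, unramified outside $Np$, with a $G_{\mathbb Q_p}$-stable rank-one direct summand $F^+T$. The field $K$ is imaginary quadratic with $(D_K,Np)=1$. We assume (H1)–(H3).

**Lemma 3.1.** *Some $\iota\in G_{\mathbb Q}\setminus G_K$ acts trivially on $T$, so $G_K$ and $G_{\mathbb Q}$ have the same image. This image contains a scalar $z\not\equiv1\pmod{\mathfrak m}$.*

*Proof.* Take $\iota$ in the inertia group of a prime dividing $D_K$.

By Dickson's classification, the projective image of $\bar T$ is dihedral, $A_4$, $S_4$, $A_5$, $\mathrm{PSL}_2(\mathbb F_{p^j})$ or $\mathrm{PGL}_2(\mathbb F_{p^j})$. Its cyclic quotients have order at most $3$. The determinant of $\bar T$ has order $p-1\ge4$, so some $g$ acts on $\bar T$ as a scalar $\bar z\ne1$. The powers $g^{|k|^j}$ converge on $T$ to the Teichmüller lift of $\bar z$. ∎

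### 3.1. Local conditions

For an $R$-module $M$ of finite length, put $T_M=T\otimes_RM$. Its Cartier dual is $T_{M^\vee}$. Let $L_v(M)\subset H^1(K_v,T_M)$ be the unramified subgroup if $v\nmid p$, and the image of $H^1(K_v,F^+T_M)$ if $v\mid p$. By local duality, $L_v(M)$ and $L_v(M^\vee)$ are exact annihilators of each other.

**Lemma 3.2.** *The functor $L_v$ preserves surjections. If $M'\subset M$, then $L_v(M')$ is the inverse image of $L_v(M)$.*

*Proof.* The second statement is dual to the first. For $v\mid p$, (H2), dévissage and duality give $H^2(K_v,F^+T_M)=0$ for all $M$, which suffices.

For $v\nmid p$, let $U(M)$ be the summand of $T_M^{I_v}$ on which $\mathrm{Fr}_v-1$ is nilpotent, and put $U(R)=\varprojlim U(R_s)$. The functor $U$ is left exact, and $L_v(M)=U(M)/(\mathrm{Fr}_v-1)$. Condition (H3) is automatic if $v\nmid N$. With Nakayama's lemma it shows that $U(R)\to U(k)$ is onto.

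Lifts of a basis of $U(k)$ span a free direct summand $T_0$ of $T$, and $T_0\otimes M\subset U(M)$. Left exactness bounds the length of $U(M)$ by $\dim U(k)\cdot\operatorname{length}M$. So $U(M)=T_0\otimes M$, which preserves surjections. ∎

Let $\mathrm{Sel}(M)\subset H^1(K,T_M)$ be the Selmer group for these conditions. Since $H^0(K,T_M)=0$, Lemma 3.2 shows that $\mathrm{Sel}$ is left exact. Extend it to direct limits and put $X=\mathrm{Sel}(R^\vee)^\vee$. Applying left exactness to the dual of a free presentation of $M$ gives
$$\mathrm{Sel}(M^\vee)^\vee=X\otimes_RM.\tag{3.1}$$
In particular $X$ is finitely generated.

### 3.2. Kolyvagin primes

Let $S$ be a local $R$-algebra of finite cardinality, with residue field $\mathbb F$. Let $\mathcal P(S)$ be the set of primes $\ell\nmid Np$, inert in $K$, such that $\ell+1$ and $a_\ell=\operatorname{tr}(\mathrm{Fr}_\ell\mid T)$ vanish in $S$. Call $(S,\mathcal P)$ *admissible* if $\mathcal P_t\subset\mathcal P\subset\mathcal P(S)$ for large $t$. Fix such a pair. From now on $M$ is a finite $S$-module.

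For $\ell\in\mathcal P$, fix a decomposition group, a Frobenius lift $\phi_\ell$ in it, and a lift $\sigma_\ell$ of a generator of tame inertia. On $T_S$ the element $\phi_\ell$ is an involution of trace zero. Choose bases $e_\ell^\pm$ of its eigenlines.

Evaluation at $\phi_\ell^2$ and $\sigma_\ell$ identifies $H^1(K_\ell,T_M)=\mathrm{Hom}(G_{K_\ell},T_M)$ with $T_M^2$. Conjugation by $\phi_\ell$ fixes $\phi_\ell^2$ and raises $\sigma_\ell$ to the power $\ell\equiv-1$. So a class $c$ of sign $\delta$ has coordinates $f_\ell(c),\partial_\ell(c)\in M$ defined by
$$c(\phi_\ell^2)=e_\ell^{\delta}\otimes f_\ell(c),\qquad c(\sigma_\ell)=e_\ell^{-\delta}\otimes\partial_\ell(c).$$
The class is unramified when $\partial_\ell(c)=0$, and transverse when $f_\ell(c)=0$.

For $p^j\mid\ell+1$, the cup product on $H^1(K_\ell,\mathbb Z/p^j)\cong(\mathbb Z/p^j)^2$ is perfect and alternating. Hence the Tate pairing of $c$ and $c'$ is a fixed unit times
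$$(c(\phi_\ell^2),c'(\sigma_\ell))-(c(\sigma_\ell),c'(\phi_\ell^2)).$$
The pairing on $T$ is alternating too. So opposite signs are orthogonal and, after rescaling $e_\ell^+$, the pairing on classes of sign $\delta$ is
$$\delta\big(\langle f_\ell c,\partial_\ell c'\rangle+\langle\partial_\ell c,f_\ell c'\rangle\big).$$

Let $W(M)\subset H^1(K,T_M)$ consist of the classes lying in $L_v(M)$ for all $v$ not above $\mathcal P$. Global reciprocity says
$$\sum_{\ell\in\mathcal P}\big(\langle f_\ell c,\partial_\ell c'\rangle+\langle\partial_\ell c,f_\ell c'\rangle\big)=0\qquad(c\in W^\delta(M),\ c'\in W^\delta(M^\vee)).\tag{3.2}$$
For $M=\mathbb F\cong\mathbb F^\vee$ we may read the brackets as products in $\mathbb F$.

For a finite set $n\subset\mathcal P$, put
$$(x^n_\ell,y^n_\ell)=\begin{cases}(\partial_\ell,f_\ell)&\ell\notin n,\\(f_\ell,\partial_\ell)&\ell\in n.\end{cases}$$
Let $\mathrm{Sel}^\delta_n(M)\subset W^\delta(M)$ be the common kernel of all the $x_\ell^n$. This is the Selmer group transverse at $n$, and it is left exact in $M$. Write
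$$\mathrm{Sel}_n=\mathrm{Sel}^+_n\oplus\mathrm{Sel}^-_n,\qquad d^\delta(n)=\dim_{\mathbb F}\mathrm{Sel}_n^\delta(\mathbb F),\qquad d(n)=d^+(n)+d^-(n).$$

**Lemma 3.3.** *For each sign, let $(c_i^\pm)_{i\in I^\pm}$ be finitely many classes in $H^1(K,T_S)^\pm$ whose reductions are linearly independent over $\mathbb F$. There are additive subgroups $H^\pm\subset S^{I^\pm}$, spanning $S^{I^\pm}$ over $S$, with the following property. For every $(h^+,h^-)\in H^+\times H^-$ there are infinitely many $\ell\in\mathcal P$ such that, for both signs, $(f_\ell(c_i^\pm))_i$ is a unit multiple of $h^\pm$.*

*Proof.* Let $L=K(T/\mathfrak m^tT)$ with $t$ large. The central scalar of Lemma 3.1 gives $H^1(L/K,T_{\mathbb F})=0$. So the reductions stay independent on $G_L$.

The classes define a $G_K$-equivariant homomorphism $G_L\to T_S^{I^+}\oplus T_S^{I^-}$. Let $B$ be its image. If $B$ did not span, its reduction would be killed by a non-zero $G_K$-map to $T_{\mathbb F}$. By Schur's lemma this would be a linear relation among the reductions. So $B$ spans.

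For $\gamma\notin G_K$ and $g\in G_L$ we have $c_i^\pm(\gamma g\gamma^{-1})=\pm\gamma c_i^\pm(g)$. Taking $\gamma=\iota$ shows that $B=B^+\oplus B^-$ with $B^\pm\subset T_S^{I^\pm}$. Taking $\gamma=\tau$ gives
$$c_i^\pm((\tau g)^2)=(1\pm\tau)c_i^\pm(g).$$
Put $H^\pm=(1\pm\tau)B^\pm$, using bases of the eigenlines of $\tau$. By Chebotarev's theorem, infinitely many $\ell$ have Frobenius conjugate to $\tau g$ in a finite Galois extension that contains $L$ and splits the classes. These primes lie in $\mathcal P_t$. Passing to the fixed decomposition group and the bases $e_\ell^\pm$ introduces one unit for each sign. ∎

Apply the lemma with $S=\mathbb F$. Given a non-zero class of each sign, we can then prescribe independently whether $f_\ell$ vanishes on each of them.

**Lemma 3.4.** (a) *If $\ell\notin n$, then $d^\delta(n\ell)\le d^\delta(n)+1$. If $f_\ell$ is non-zero on $\mathrm{Sel}_n^\delta(\mathbb F)$, its kernel there is $\mathrm{Sel}^\delta_{n\ell}(\mathbb F)$.*

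(b) *For each $\delta$ there is an $a$ with $d^\delta(a)=0$. There is a $b$ with $d(b)\le1$.*

*Proof.* (a) The kernel of $\partial_\ell$ on $\mathrm{Sel}^\delta_{n\ell}$ equals the kernel of $f_\ell$ on $\mathrm{Sel}_n^\delta$. For $c\in\mathrm{Sel}_n^\delta(\mathbb F)$ and $c'\in\mathrm{Sel}^\delta_{n\ell}(\mathbb F)$, (3.2) gives $f_\ell(c)\partial_\ell(c')=0$. Both claims follow.

(b) By (a) and Lemma 3.3, one new prime can lower all the non-zero numbers among $d^+,d^-$ at once. This gives $a$, and it lowers $d$ when both numbers are positive. A pair $(e,0)$ with $e\ge2$ becomes $(e-1,0)$, or becomes $(e-1,1)$ and then $(e-2,0)$. So $d$ can be lowered whenever $d\ge2$. ∎

Write $\triangle$ for symmetric difference.

**Proposition 3.5.** *Suppose $d^\delta(a)=0$. Then $(x_\ell^a)_\ell:W^\delta(M)\to\bigoplus_{\ell\in\mathcal P}M$ is an isomorphism for every $M$. Let $(c_q)_{q\in\mathcal P}$ be the resulting basis of $W^\delta(S)$, and put $A_{\ell q}=y_\ell^a(c_q)$. The matrix $A$ is alternating, and for every $n$,*
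$$\mathrm{Sel}_n^\delta(M)\cong\ker\big(A_J:M^J\to M^J\big),\qquad J=n\triangle a .$$
*In particular $X^\delta\otimes S\cong\operatorname{coker}A_a$ and $d^\delta(n)\equiv|n\triangle a|\pmod2$.*

*Proof.* By dévissage, $\mathrm{Sel}_a^\delta(M)=0$ for all $M$. Let $m\supset a$ be finite, and let $W_m^\delta(M)$ be the subgroup unramified at $\mathcal P\setminus m$. The conditions defining $\mathrm{Sel}_a$ are self-dual, so Poitou–Tate duality gives an exact sequence
$$0\to\mathrm{Sel}_a^\delta(M)\to W_m^\delta(M)\xrightarrow{x^a}M^m\to\mathrm{Sel}_a^\delta(M^\vee)^\vee .$$
Both Selmer groups vanish. Taking the union over $m$ proves the first claim.

By functoriality for maps $S\to M$, we have $y^a=Ax^a$ on every $W^\delta(M)$. Apply (3.2) to $c_q$ and to the images of $c_\ell$ under all maps $S\to S^\vee$. This gives $A_{\ell q}+A_{q\ell}=0$.

Finally, $\mathrm{Sel}_n^\delta$ is defined by $x_\ell^a=0$ for $\ell\notin J$ and $y_\ell^a=0$ for $\ell\in J$. The last assertions follow from (3.1) and from the fact that alternating matrices over a field have even rank. ∎

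It follows that the parity of $d(n)$ does not depend on $n$.

## 4. The module of Kolyvagin systems

Let $\mathrm{KS}(M,\mathcal P)$ be the module of families $\kappa_n\in\mathrm{Sel}_n(M)$, indexed by the finite sets $n\subset\mathcal P$, such that
$$\kappa_{n\ell}(\sigma_\ell)=\kappa_n(\phi_\ell^2)\qquad(\ell\notin n).$$
Each such family is a sum of two families in which $\kappa_n$ has sign $\pm(-1)^{|n|}$. For these, the relation reads
$$y_\ell^n(\kappa_n)=y_\ell^{n\triangle\ell}(\kappa_{n\triangle\ell})\qquad\text{for all }n,\ell.\tag{4.1}$$
In particular $\mathrm{loc}_\ell\kappa_n=0$ if and only if $\mathrm{loc}_\ell\kappa_{n\triangle\ell}=0$.

**Theorem 4.1.** *Let $(S,\mathcal P)$ be admissible. If $d(1)$ is even, then $\mathrm{KS}(S,\mathcal P)=0$. If $d(1)$ is odd, let $\epsilon$ be the sign with $d^\epsilon(1)$ odd. Then $\mathrm{KS}(S,\mathcal P)$ is free of rank one, and a generator $\pi$ has the following properties.*

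(a) *The class $\pi_n$ has sign $\epsilon_{|n|}$. If $d(n)=1$, its reduction spans $\mathrm{Sel}_n(\mathbb F)$.*

(b) *The elements $f_\ell(\pi_n)$ with $|n|=r$ generate the ideal $\mathrm{Pf}_r(X^{-\epsilon_r}\otimes S)\,\mathrm{Pf}_{r+1}(X^{\epsilon_r}\otimes S)$.*

(c) *The classes $\pi_n$ generate $W(S)$. The module $X^\delta\otimes S$ is the quotient of $\bigoplus_{\ell\in\mathcal P}S[\ell]$ by the elements $\sum_{\ell\mid n}\partial_\ell(\pi_n)[\ell]$ with $\epsilon_{|n|}=\delta$.*

*Proof.* Fix $b$ with $d(b)\le1$.

**Step 1. A Kolyvagin system with $\kappa_b=0$ is zero.**

The systems with $\kappa_b=0$ form a left exact functor of $M$. So we may take $M=\mathbb F$, and we may assume that the signs alternate. Suppose $\kappa\neq0$, and let $e\ge1$ be the least value of $|n\triangle b|$ with $\kappa_n\ne0$.

Consider any $n$ attaining this minimum. By (4.1), $\mathrm{loc}_q\kappa_n=0$ for all $q\in n\triangle b$. Hence $\kappa_n\in\mathrm{Sel}_b(\mathbb F)$. If $d(b)=0$, this is already a contradiction. Otherwise we have shown:

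$(*)$ If $|n\triangle b|=e$ and $\kappa_n\ne0$, then $\kappa_n$ spans $\mathrm{Sel}_b(\mathbb F)$ and is locally trivial at $n\triangle b$.

Fix such an $n$, let $\delta$ be the sign of $\kappa_n$, and fix $q_0\in n\triangle b$. Since $d^{-\delta}(b)=0$, Proposition 3.5 gives a non-zero $c\in W^{-\delta}(\mathbb F)$ with $x_q^b(c)=0$ for all $q\neq q_0$. Choose $\ell\notin n\cup b$ with $f_\ell(\kappa_n)\ne0$ and $f_\ell(c)\ne0$.

For $q\in n\triangle b$, the set $n'=(n\ell)\triangle q$ satisfies $|n'\triangle b|=e$ and $\ell\in n'\triangle b$. The line $\mathrm{Sel}_b(\mathbb F)$ is not locally trivial at $\ell$, so $(*)$ forces $\kappa_{n'}=0$. By (4.1), $\mathrm{loc}_q\kappa_{n\ell}=0$.

Now apply (3.2) to $c$ and $\kappa_{n\ell}$. The terms at $n\triangle b$ vanish, as just shown. At every other $q\ne\ell$, both classes are killed by $x_q^b$. What remains is
$$0=f_\ell(c)\,\partial_\ell(\kappa_{n\ell})=f_\ell(c)f_\ell(\kappa_n),$$
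a contradiction.

If $d(1)$ is even, then $d(b)=0$ and $\mathrm{Sel}_b(S)=0$, so $\mathrm{KS}(S,\mathcal P)=0$. From now on $d(b)=1$.

**Step 2. Construction of a generator.**

Choose $\ell_0\notin b$ with $f_{\ell_0}\neq0$ on $\mathrm{Sel}_b(\mathbb F)$. By Lemma 3.4 we can label the sets $b$ and $b\ell_0$ as $a^+$ and $a^-$, in some order, so that $d^\pm(a^\pm)=0$. Let $c_q^\pm$ and $A^\pm$ be given by Proposition 3.5. Order $\mathcal P$ totally, with $\ell_0$ as the largest element.

The sets $J_n^\pm=n\triangle a^\pm$ differ only in $\ell_0$. For $\delta=\epsilon_{|n|}$, the set $J=J_n^\delta$ has odd size and $J_n^{-\delta}$ has even size. Define
$$\psi(n)=\mathrm{Pf}\big(A^{-\delta}_{J_n^{-\delta}}\big),\qquad\pi_n=\psi(n)\sum_{q\in J}\mathrm{sg}(q,J)\,\mathrm{Pf}(A^\delta_{J\setminus q})\,c_q^\delta.\tag{4.2}$$
By (2.1), $\pi_n\in\mathrm{Sel}_n^\delta(S)$, and for every $\ell\in\mathcal P$,
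$$y_\ell^n(\pi_n)=\mathrm{sg}(\ell,J)\,\psi(n)\,\psi(n\triangle\ell).\tag{4.3}$$
The sign $\mathrm{sg}(\ell,J)$ does not change when $\ell$ or $\ell_0$ is added to or removed from $J$. So the right side of (4.3) is unchanged under $n\mapsto n\triangle\ell$. This proves (4.1), and $\pi$ is a Kolyvagin system.

For $n=b$, the two index sets are $\emptyset$ and $\{\ell_0\}$. So $\mathrm{Sel}_b(S)$ is free with basis $\pi_b$. By Step 1, $\mathrm{KS}(S,\mathcal P)$ is free with basis $\pi$.

If $d(n)=1$, then $\psi(n)$ is a unit, and so is some $\mathrm{Pf}(A^\delta_{J\setminus q})$. This proves (a).

**Step 3. The ideals.**

Exactly one of the matrices $A^\pm_{J_n^\pm}$ has size congruent to $i$ modulo $2$. Let $\mathfrak p_i(n)$ be its ideal $\mathrm{Pf}_i$. We claim that, for $i\not\equiv j\pmod 2$,
$$\sum_{\ell\notin n}\mathfrak p_i(n\ell)\,\mathfrak p_j(n\ell)=\mathfrak p_{i+1}(n)\,\mathfrak p_{j+1}(n).\tag{4.4}$$
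The inclusion $\subset$ is Lemma 2.1(a).

For the converse, assume by symmetry that $\mathfrak p_{i+1}(n)$ belongs to the sign $+$. Suppose first that $i<|J_n^+|$ and $j<|J_n^-|$. Take subsets $I^\pm\subset J_n^\pm$ of the odd sizes $|J_n^+|-i$ and $|J_n^-|-j$. For $\ell\notin n\cup a^+\cup a^-$, the left side of (4.4) contains
$$\mathrm{Pf}(A^+_{I^+\cup\ell})\,\mathrm{Pf}(A^-_{I^-\cup\ell})=\pm\prod_{\delta=\pm}\ \sum_{q\in I^\delta}\mathrm{sg}(q,I^\delta)\,\mathrm{Pf}(A^\delta_{I^\delta\setminus q})\,f_\ell(c_q^\delta).$$
By Lemma 3.3 and bilinearity, it contains each product $\mathrm{Pf}(A^+_{I^+\setminus q})\,\mathrm{Pf}(A^-_{I^-\setminus q'})$. These products generate the right side.

If $i>|J_n^+|$, both factors of sign $+$ in (4.4) are unit ideals, and we omit that sign from the argument. The same applies if $j>|J_n^-|$. Equality is excluded by parity. This proves (4.4).

Taking $i=0$ and $j$ large gives $\sum_\ell\mathfrak p_0(n\ell)=\mathfrak p_1(n)$. By (4.3), the $f_\ell(\pi_n)$ for fixed $n$ therefore generate $\mathfrak p_0(n)\mathfrak p_1(n)$. Sum over $|n|=r$ and apply (4.4) $r$ times. The result is $\mathfrak p_r(1)\mathfrak p_{r+1}(1)$, which proves (b).

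**Step 4. Generation.**

The module $W^\delta(S)$ is free with reduction $W^\delta(\mathbb F)$, and the maximal ideal of $S$ is nilpotent. So it suffices to show that no non-zero linear form $\mu$ on $W^\delta(\mathbb F)$ kills the reductions of all the $\pi_n$ of sign $\delta$.

Consider the sets $n$ for which $\mathrm{Sel}_n^\delta(\mathbb F)$ is a line $\mathbb Fv$ with $\mu(v)\neq0$. There is one: take $n=a^\delta\triangle q$, where $\mu$ does not kill the reduction of $c_q^\delta$. Choose such an $n$ for which the even number $d^{-\delta}(n)$ is least.

Suppose $d^{-\delta}(n)\ge2$. Choose $\ell\notin n$ with $f_\ell(v)=0$ and with $f_\ell\ne0$ on $\mathrm{Sel}_n^{-\delta}(\mathbb F)$. The space $\mathrm{Sel}^\delta_{n\ell}(\mathbb F)$ contains $v$ and has even dimension at most $2$, so it is a plane. Let $w$ span the kernel of $\mu$ on this plane.

Now choose $\ell'\notin n\ell$ with $f_{\ell'}(w)\ne0$ and with $f_{\ell'}\ne0$ on $\mathrm{Sel}^{-\delta}_{n\ell}(\mathbb F)$. By Lemma 3.4, $\mathrm{Sel}^\delta_{n\ell\ell'}(\mathbb F)$ is a line in the plane other than $\mathbb Fw$, and $d^{-\delta}(n\ell\ell')=d^{-\delta}(n)-2$. This contradicts minimality.

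Thus $d(n)=1$, and by (a) the form $\mu$ does not kill the reduction of $\pi_n$. So the $\pi_n$ generate $W(S)$.

It remains to compute the cokernel of $\partial=(\partial_\ell):W^\delta(S)\to\bigoplus_\ell S[\ell]$. With $a=a^\delta$,
$$\partial c_q^\delta=\sum_{\ell\in a}A^\delta_{\ell q}[\ell]\quad(q\in a),\qquad\partial c_q^\delta=[q]+\sum_{\ell\in a}A^\delta_{\ell q}[\ell]\quad(q\notin a).$$
The second family of relations eliminates the generators outside $a$. So the cokernel is $\operatorname{coker}A_a^\delta\cong X^\delta\otimes S$. This proves (c). ∎

**Corollary 4.2.** *Suppose that $\dim_kX/\mathfrak mX$ is odd. Let $(S,\mathcal P)$ and $(S',\mathcal P')$ be admissible, with an $R$-algebra map $S\to S'$ and with $\mathcal P'\subset\mathcal P$. Then $\mathrm{KS}(S,\mathcal P)\to\mathrm{KS}(S',\mathcal P')$ sends generators to generators. Hence the module of universal Kolyvagin systems*
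$$\overline{\mathrm{KS}}=\varprojlim_s\varinjlim_t\mathrm{KS}(R_s,\mathcal P_t)$$
*is free of rank one over $R$. If the dimension is even, then $\overline{\mathrm{KS}}=0$.*

*Proof.* In the odd case choose $b\subset\mathcal P'$ with $d(b)=1$. This dimension is unchanged by extension of the residue field. By Theorem 4.1(a), a system on either side is a generator exactly when its class at $b$ has non-zero reduction. The assertions about $\overline{\mathrm{KS}}$ follow by passing to the limit. ∎

## 5. Big Heegner points

Return to the setting of §1. The constructions in [Bü] and [MZ] give the derivative classes below, but [MZ] and [DLVZ] allow a twisted finite–singular relation. We need the exact relation, at all primes of $\mathcal P(S)$, so we prove it.

### 5.1. The Euler system

Let $K[n]$ be the ring class field of conductor $n$. Howard [Ho2, §2.2] constructs $\mathfrak X_n\in H^1(K[n],T)$ as the limit over $s$ of the twisted Kummer images of
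$$U_p^{-s}\sum_{\gamma\in\mathrm{Gal}(K[np^s]/K[n])}\Theta(\gamma)^{-1}\,e\,h_{n,s}^\gamma.\tag{5.1}$$
Here $h_{n,s}$ is a CM point of conductor $np^s$ and level $\Gamma_0(N)\cap\Gamma_1(p^s)$, each $\gamma$ is lifted to $G_{K[n]}$, and $e$ is the ordinary projector times a tame-character idempotent.

These classes lie in the Greenberg Selmer group [Ho2, Proposition 2.4.5]. For inert $\ell\nmid nNp$ they satisfy $\mathrm{cor}\,\mathfrak X_{n\ell}=T_\ell\mathfrak X_n$ [Ho2, Proposition 2.3.1].

Put $z_n=\prod_{\ell\mid n}\Theta(\phi_\ell)^{-1}\cdot\mathfrak X_n$. Since $a_\ell=\Theta(\phi_\ell)^{-1}T_\ell$,
$$\mathrm{cor}\,z_{n\ell}=a_\ell z_n.\tag{5.2}$$
Ring class fields are generalized dihedral over $\mathbb Q$, so $\phi_\ell^2$ fixes $K[n\ell]$. For $\gamma\in G_K$, the congruence relation (cf. [Ho2, Proposition 2.3.2]) takes the form
$$(\gamma z_{n\ell})(\phi_\ell^2)=\phi_\ell\cdot(\gamma z_n)(\phi_\ell^2)\quad\text{in }T/(\phi_\ell^2-1)T.\tag{5.3}$$

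Let us check the normalization in (5.3). There is an $\ell$-isogeny $h_{n,s}\to h_{n\ell,s}$ respecting level structures. Every conjugate of it reduces to the Frobenius isogeny above $\ell$, because the reduction is supersingular. The same elements $\gamma$ can be used in (5.1) for $n$ and for $n\ell$. The local Kummer class depends only on the reduction of the point. Finally, the untwisted Frobenius is $\Theta(\phi_\ell)$ times the twisted one, and this factor cancels in $z_{n\ell}$.

### 5.2. Derivative classes

Let $(S,\mathcal P)$ be admissible. For $n\subset\mathcal P$ put
$$D_\ell=\sum_{i=0}^{\ell}i\sigma_\ell^i,\qquad\Delta_n=\Big(\sum_\gamma\gamma\Big)\prod_{\ell\mid n}D_\ell,$$
where $\gamma$ runs over fixed representatives in $G_K$ of $\mathrm{Gal}(K[1]/K)$.

By (5.2) and the identity $(\sigma_\ell-1)D_\ell=\ell+1-\sum_i\sigma_\ell^i$, the image of $\Delta_nz_n$ in $H^1(K[n],T_S)$ is Galois invariant. Also $H^0(K[n],T_S)=0$, since $K[n]/K$ is abelian and $\bar T|_{G_K}$ is absolutely irreducible. So this image descends to a unique class $\kappa'_n\in H^1(K,T_S)$.

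**Proposition 5.1.** *The classes $\kappa_n=(-1)^{r(r+1)/2}\tau^r\kappa'_n$, where $r=|n|$, form an element of $\mathrm{KS}(S,\mathcal P)$.*

*Proof.* The extension $K[n]/K$ is unramified outside $n$, so $\kappa'_n$ is unramified outside $np$. For $v\mid p$, its image in $H^1(K_v,F^-T_S)$ is unramified. The unramified subgroup has the same order as $H^0(K_v,F^-T_S)=0$. So $\kappa'_n\in L_v(S)$.

Fix $\ell\notin n$. Write $\phi=\phi_\ell$, $F=\phi^2$, $\sigma=\sigma_\ell$ and $G=\mathrm{Gal}(K[n\ell]/K[n])=\langle\sigma\rangle$. We show that
$$\kappa'_{n\ell}(F)=0,\qquad\kappa'_{n\ell}(\sigma)=\phi\,\kappa'_n(F).\tag{5.4}$$

Let $x$ be a cocycle for $\Delta_nz_n$. By Shapiro's lemma, $\Delta_nz_{n\ell}$ corresponds to a cocycle $Y=\sum_iY_i\sigma^i$ of $G_{K[n]}$ with values in $T[G]$. The restriction of $Y_i$ to $G_{K[n\ell]}$ represents $\sigma^i\Delta_nz_{n\ell}$, and $\sum_iY_i$ represents the corestriction. By (5.2), after changing $Y$ by a coboundary we have $\sum_iY_i=a_\ell x$.

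This sum vanishes in $T_S$. Hence $Z=\sum_iiY_i$ is a cocycle of $G_{K[n]}$ with values in $T_S$. It restricts to $D_\ell\Delta_nz_{n\ell}$, so it represents the restriction of $\kappa'_{n\ell}$.

The class $\Delta_nz_{n\ell}$ is unramified above $\ell$, and inertia surjects onto $G$. So on inertia $Y$ is the coboundary of some $\sum_ib_i\sigma^i$. Subtracting this coboundary leaves a cocycle whose values on the decomposition group are inertia invariant. Thus, for some $w\in T$,
$$Y_i(\sigma)=b_{i-1}-b_i,\qquad Y_i(F)=w+(F-1)b_i .$$
Put $\beta=\sum_ib_i$. In $T_S$ we obtain $Z(\sigma)=\beta$ and $Z(F)=\frac{\ell(\ell+1)}2w=0$.

By (5.3), $w=\phi x(F)+(F-1)u$ for some $u\in T$. Summing the $Y_i(F)$ gives $a_\ell x(F)=(\ell+1)w+(F-1)\beta$. Since $a_\ell=\phi+\ell\phi^{-1}$ on $T$,
$$(F-1)\big(\beta+(\ell+1)u\big)=\big(a_\ell-(\ell+1)\phi\big)x(F)=-\ell(F-1)\phi^{-1}x(F).$$
The determinant of $F-1$ is $(\ell+1)^2-a_\ell^2$. It is non-zero in the domain $R$, by the Weil bound at a weight-two specialization. Cancelling $F-1$ and passing to $T_S$ gives $\beta=\phi x(F)$. This proves (5.4).

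Finally, every class $c\in H^1(K,T_S)$ satisfies $(\tau c)(F)=\phi c(F)$ and $(\tau c)(\sigma)=-\phi c(\sigma)$. So (5.4) gives $\kappa_{n\ell}(F)=0$ and $\kappa_{n\ell}(\sigma)=\kappa_n(F)$. ∎

These systems are compatible as $S$ varies, and they define $\kappa\in\overline{\mathrm{KS}}$. By Theorem 4.1 each $\kappa_n$ is a $\tau$-eigenclass, so $\kappa_n=\pm\kappa'_n$. Thus they are the derivative classes used in [DLVZ], up to units. Rescaling the classes by units changes neither $\mathfrak C_r$ nor the module of relations in Theorem A(3).

### 5.3. Proof of Theorem A

(1) Fix a minimal surjection $R^m\to X^\pm$. By Proposition 3.5 and the first two paragraphs of the proof of Lemma 2.1(b), the kernel of $R_s^m\to X^\pm/\mathfrak m^sX^\pm$ is the image of an alternating $m\times m$ matrix. These matrices form an inverse system of non-empty finite sets. A compatible sequence gives an alternating presentation of $X^\pm$. Since $\kappa\ne0$, Corollary 4.2 shows that the two sizes have odd sum.

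(2) Freeness is Corollary 4.2. By Theorem 4.1(b) and Lemma 2.1(a,b), the ideal of $R_s$ in the definition of $\mathfrak C_r$ is $\theta\,\mathfrak P_r\mathfrak P_{r+1}R_s$, for every $t\ge s$. Now take the limit over $s$.

The formula for the Fitting ideals is Lemma 2.1(c). Since $\mathrm{Fitt}_0(X^\epsilon)=0$, it gives
$$\mathrm{Fitt}_1(X)=\mathrm{Fitt}_0(X^{-\epsilon})\,\mathrm{Fitt}_1(X^\epsilon)=\mathfrak P_0^2\mathfrak P_1^2 .$$

(3) The presentation is Theorem 4.1(c). By (2), the coordinates of $\kappa$ determine $\theta$ up to a unit. Given $s$, the Artin–Rees lemma gives $t\ge s$ with $(\mathfrak m^t:\theta)\subset\mathfrak m^s$. For $n\subset\mathcal P_t$, dividing $\partial_\ell(\kappa_n)\in R_t$ by $\theta$ therefore determines $\partial_\ell(\pi_n)\in R_s$. So every $X^\pm/\mathfrak m^sX^\pm$ is determined.

Two finitely generated modules that are isomorphic modulo every $\mathfrak m^s$ are isomorphic, because the isomorphisms form an inverse system of non-empty finite sets. ∎

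### 5.4. Proof of Corollary B

(1) Write $T_\eta=T\otimes_\eta\mathcal O$. By Lemma 3.2, $\varprojlim_jL_v(\mathcal O/p^j)$ surjects onto each $L_v(\mathcal O/p^j)$. Hence our local conditions on $T_\eta\otimes\mathbb Q_p/\mathbb Z_p$ are the images of the unramified and ordinary conditions on $T_\eta\otimes\mathbb Q_p$, as in [DLVZ, §4.1]. Now apply (3.1) to $M=\mathcal O/p^j$ and pass to the limit.

(2) Over $V$, an alternating matrix is congruent to the direct sum of a zero matrix and blocks $\varpi^d\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. This gives the decomposition. Put $\delta=-\epsilon_r$, so that $r\equiv r^\delta\pmod 2$. The ideal $\eta(\mathfrak P_r)V$ is zero if $r<r^\delta$. Otherwise its valuation is $\sum_{i\ge(r-r^\delta)/2}d_i^\delta$. Substitute this in $\mathfrak C_r=\theta\mathfrak P_r\mathfrak P_{r+1}$.

(3) By (4.2), the coefficients of $\kappa_1$ in the basis $(c_q^\epsilon)$ of $W^\epsilon(R_s)$ generate $\mathfrak C_0R_s$. So $\kappa_1$ and $\mathfrak C_0$ have the same annihilator in $R$. Finally, $\mathfrak C_0^2=\theta^2\mathrm{Fitt}_1(X)$ is non-zero exactly when the rank of $X$, which is odd, equals one. ∎

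## 6. Proof of Theorem C

Let $\eta$ take values in $\mathcal O$, and put $\alpha=\eta(U_p)$. Choose a Hecke- and Galois-equivariant surjection $\varphi:\mathrm{Ta}_pJ_0(N)\otimes\mathcal O\to T_f$ onto a lattice in the representation of $f$. By (H1) we may identify $T_f$ with $T_\eta$.

Let $y_n\in H^1(K[n],T_f)$ be the classical Heegner class. Let $c(n)\in H^1(K,T_f/I_n)$ be the class obtained from $\Delta_ny_n$, where $I_n\subset\mathcal O$ is generated by $\ell+1$ and $a_\ell(f)$ for $\ell\mid n$. We use two known theorems, stated here in the setting of §1.1.

* **Sweeting [Sw, Theorem A].** Let $f$ be non-CM and ordinary. Suppose its residual representation is absolutely irreducible, and the residual image of $G_K$ contains a non-trivial scalar. If $p$ is inert, suppose also that some prime divides $N$ exactly once. Then some $c(n)$ is non-zero.

* **Burungale–Castella–Grossi–Skinner [BCGS, Theorem B]; see also [CS, §1.1].** Let $E$ be an optimal elliptic curve with good ordinary reduction at $p$ and surjective mod $p$ representation. Suppose $p$ splits in $K$ and $D_K$ is odd. Then the least $p$-divisibility index of the classes $c(n)$ is $\sum_{\ell\mid N}\mathrm{ord}_p\,c_\ell(E)$, where the $c_\ell(E)$ are the Tamagawa numbers.

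We compare $c(n)$ with $\eta(\kappa_n)$. Consider the two maps from the modular curve of level $\Gamma_0(N)\cap\Gamma_1(p)$ to $X_0(N)$,
$$\beta_1(E,C,P)=(E,C),\qquad\beta_2(E,C,P)=(E/\langle P\rangle,C).$$
On divisors they satisfy $\beta_1U_p=T_p\beta_1-\beta_2$ and $\beta_2U_p=p\beta_1$. Hence $\Phi=\varphi\circ(\beta_1-\alpha^{-1}\beta_2)$ satisfies $\Phi U_p=\alpha\Phi$. It is equivariant for the other Hecke operators and invariant under the diamond operators. So it induces a Galois-equivariant map $T_\eta\to T_f$, which is multiplication by some $u\in\mathcal O$.

Extend the Kummer map on $X_0(N)$ to all divisors by $D\mapsto D-(\deg D)\infty$. This commutes with $T_p$, so $\Phi$ absorbs the idempotent $e$ in (5.1). The points $\beta_1h_{n,1}$ and $\beta_2h_{n,1}$ are the Heegner points of conductors $np$ and $n$. Thus (5.1) with $s=1$ gives
$$u\,\eta(z_n)=\alpha^{-1}\big(\mathrm{cor}\,y_{np}-\alpha^{-1}[K[np]:K[n]]\,y_n\big).$$
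If $p=\mathfrak p\bar{\mathfrak p}$ splits, then $\mathrm{cor}\,y_{np}=(a_p(f)-\mathrm{Fr}_{\mathfrak p}-\mathrm{Fr}_{\bar{\mathfrak p}})y_n$ and the degree is $p-1$. If $p$ is inert, then $\mathrm{cor}\,y_{np}=a_p(f)y_n$ and the degree is $p+1$. Using $a_p(f)=\alpha+p/\alpha$, we get
$$u\,\eta(z_n)=\begin{cases}(1-\alpha^{-1}\mathrm{Fr}_{\mathfrak p})(1-\alpha^{-1}\mathrm{Fr}_{\bar{\mathfrak p}})\,y_n&p\text{ split},\\(1-\alpha^{-2})\,y_n&p\text{ inert}.\end{cases}$$
The Frobenius elements act trivially on derivative classes. By (H2), the resulting factor $(1-\alpha^{-1})^2$ or $1-\alpha^{-2}$ is a unit. Therefore
$$c(n)=(\text{unit})\cdot u\,\eta(\kappa_n).\tag{6.1}$$

Put $\theta=0$ if $\kappa=0$. For a finite quotient $S$ of $\mathcal O$, Proposition 5.1 gives a Kolyvagin system on the full set $\mathcal P(S)$. Its restriction to $\mathcal P_t$ is the image of $\kappa$, and restriction is an isomorphism by Theorem 4.1 and Corollary 4.2. So the whole system is divisible by $\eta(\theta)$. By (6.1),
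$$c(n)\in\eta(\theta)\,\mathrm{Sel}_n(\mathcal O/I_n)\qquad\text{for every }n.\tag{6.2}$$
For $n=1$ this is understood in the limit. By §5.4(1) and Lemma 3.2, these are the usual transverse Selmer groups.

(1) The scalar hypothesis in Sweeting's theorem holds by Lemma 3.1. So some $c(n)$ is non-zero, and (6.2) gives $\eta(\theta)\ne0$.

(2) Take $E$ optimal. For $\ell\mid N$, the group $H^1_{\rm ur}(\mathbb Q_\ell,E[p^\infty])$ is finite, of order the $p$-part of $c_\ell(E)$. It is divisible by Lemma 3.2, so $p\nmid c_\ell(E)$. By [BCGS], some $c(n)$ is therefore not divisible by $p$ in its transverse Selmer group. After extending scalars to $\mathcal O$, it is not divisible by a uniformizer. By (6.2), $\eta(\theta)$ is a unit, and hence so is $\theta$. ∎
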